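\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\fourth}{\tfrac14}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
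\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity of Homogeneous Einstein Manifolds]
{Rigidity of Homogeneous Einstein Manifolds\\ of Non-Positive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C30; Secondary 53C24, 53C25, 53C35}

\begin{abstract}
We prove two rigidity theorems for homogeneous Einstein manifolds of negative Ricci
curvature. First, an irreducible one which has non-positive sectional curvature and contains a
single flat plane is a symmetric space. Thus all irreducible non-symmetric examples of
non-positive curvature have algebraic rank one. The same holds for homogeneous Ricci solitons.
Secondly, we classify those of non-positive complex sectional curvature: the irreducible ones
are the symmetric spaces and the Damek--Ricci spaces with two-dimensional center. As an
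application, we prove Wolter's conjecture that homogeneous Einstein manifolds with
non-positive curvature operator are symmetric.
\end{abstract}
\maketitle

\section*{Introduction}

Our aim is to determine how far a homogeneous Einstein manifold of non-positive sectional
curvature can be from a symmetric space. A Ricci-flat manifold of non-positive curvature is
flat, so all Einstein constants in this paper are taken to be negative.

Such a manifold is a solvable Lie group $S=AN$ of Iwasawa type with a left-invariant metric,
and the dimension of the abelian group $A$ is called its algebraic rank. The examples of
Gordon and Kerr \cite{GK} display a sharp contrast between rank one and higher rank. In rank
one they found a continuous family of negatively curved Einstein metrics. In higher rank they
obtained Einstein metrics by changing signs in the structure constants of symmetric spaces,
and in each case a plane of positive curvature appeared. We show that this is unavoidable:
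\begin{quote}
{\it An irreducible homogeneous Einstein manifold of non-positive curvature and of algebraic
rank at least two is a symmetric space.}
\end{quote}
Consequently every homogeneous Einstein manifold of non-positive curvature is the product of a
symmetric space and of Gromov hyperbolic factors. Every irreducible non-symmetric Einstein
solvmanifold of higher rank, whether it comes from \cite{GK}, \cite{Tm}, \cite{Ke} or any other
construction, has sectional curvatures of both signs.

Section 1 collects the known results that we need. In Section 2 we write the curvature tensor
of a solvmanifold of Iwasawa type as the sum of a square and a remainder, and we show that the
Einstein condition makes certain weighted traces of the remainder vanish. The statement above
is proved in Section 3; see Theorems \ref{iwasawarank} and \ref{rank}. The Ricci tensor enters
only through its restriction to the flat $A$, so the theorem covers Ricci solitons as well.

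In rank one, non-positive sectional curvature gives no such rigidity, and we do not attempt a
classification. In Section 4 we consider instead the two standard stronger conditions:
non-positive complex sectional curvature and non-positive curvature operator. Under the first we
obtain a complete classification in all ranks (Theorem \ref{complex}). Besides the symmetric
spaces there is, up to scaling, exactly one irreducible example in each dimension $4k+3\geq 7$,
namely the Damek--Ricci space built on the complex Heisenberg group. These examples fail the
second condition, and we obtain the following statement, conjectured by Wolter \cite{Wt2}
(Corollary \ref{wolter}):
\begin{quote}
{\it A homogeneous Einstein manifold with non-positive curvature operator is a symmetric space.}
\end{quote}

We now compare these results with earlier work. The rank rigidity theorems of Ballmann
\cite{Ba} and Burns and Spatzier \cite{BS}, and their homogeneous version due to Heber
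\cite{Hb1}, assume that {\it every} geodesic carries a non-zero perpendicular parallel Jacobi
field. We assume the existence of just one flat. Without the Einstein condition this is far too
weak; see \cite{Dr} or Remark \ref{sharp}. We take from Ballmann's work the idea of finishing
with the Berger--Simons holonomy theorem. Our rank theorem was known for Bergman metrics of
bounded homogeneous domains, by D'Atri and Dotti Miatello \cite{DD}, and for the quaternionic
K\"ahler solvmanifolds of Alekseevskii, by Cort\'es \cite{C}. Homogeneous Einstein manifolds of
non-positive curvature were classified by Alekseevskii \cite{Al} up to dimension five and by
Nikitenko and Nikonorov \cite{NN} in dimension six. Obata \cite{O} proved Wolter's conjecture for
negatively curved almost K\"ahler manifolds, and Eberlein and Heber \cite{EH} studied the
quarter-pinched case. The results of Section 4 are homogeneous non-compact counterparts of the
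theorems of Tachibana \cite{Ta} and Brendle \cite{Br} on compact Einstein manifolds. By Brendle's
theorem, non-negative complex sectional curvature forces a compact Einstein manifold to be
locally symmetric, so our exceptional family has no compact analogue.

\section{Preliminaries}

By a {\it solvmanifold} we mean a simply-connected solvable Lie group $S$ with a left-invariant
metric. We identify left-invariant tensors on $S$ with tensors on its Lie algebra $\fs$. A
simply-connected Riemannian manifold is {\it irreducible} if it is not a Riemannian product. A
{\it flat plane} is a totally geodesic submanifold isometric to the Euclidean plane.

\begin{notation}\label{iwasawa}
Let $\fn$ be the nilradical of $\fs$ and $\fa$ its orthogonal complement. For $A\in\fa$ put
$D_A=\ad(A)_{|\fn}$. The solvmanifold is of {\it Iwasawa type} if
\begin{itemize}
\item[(i)] $[\fa,\fa]=0$;
\item[(ii)] $D_A$ is symmetric and non-zero for every non-zero $A\in\fa$;
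\item[(iii)] some $D_A$ is positive-definite.
\end{itemize}
Its {\it algebraic rank} is $\dim\fa$. For $\al\in\fa$ let
$$\fn_\al=\{X\in\fn: D_AX=\la\al,A\ra X\text{ for all }A\in\fa\},$$
and let $\Sigma=\{\al:\fn_\al\neq0\}$ be the set of {\it roots}. Then $\fn$ is the orthogonal sum of
the root spaces and $[\fn_\al,\fn_\beta]\subset\fn_{\al+\beta}$. By (iii), $\Sigma$ lies in an open
half-space. Hence two roots are either (linearly) {\it independent}, or else {\it parallel},
that is, positive multiples of each other.
\end{notation}

A homogeneous manifold with sectional curvature $K\leq0$ and negative Ricci curvature is
simply-connected \cite{Ko}. The next proposition summarizes the structure theory.

\begin{proposition}\label{structure}
Let $M$ be a simply-connected homogeneous manifold with $K\leq 0$ and without Euclidean de Rham
factor. If $M$ is Einstein, or more generally a Ricci soliton, then $M$ is isometric to a
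solvmanifold of Iwasawa type for which $\ric_{|\fa\times\fa}$ is a multiple of the inner product.
\end{proposition}

\begin{proof}
By \cite{Hz} and \cite{AW1}, $M$ is a solvmanifold for which $[\fs,\fs]^\perp$ is abelian. Heber
\cite[Section 4]{Hb2} proved that a non-flat Einstein solvmanifold with this property is
isometric to one of Iwasawa type. This settles the Einstein case.

If $M$ is a Ricci soliton, then by the theorems of Jablonski \cite{J} and Lauret \cite[Section
4]{L} it is isometric to a solvmanifold which satisfies (i) and (ii) and for which
$\ric_{|\fa\times\fa}$ is a multiple of the inner product. Azencott and Wilson \cite{AW1},
\cite{AW2} showed that in a solvmanifold with $K\leq0$ and no Euclidean factor, no non-zero
element of $[\fs,\fs]^\perp$ acts with purely imaginary spectrum, and some element acts on
$[\fs,\fs]$ with all eigenvalues of positive real part. Thus $\fn=[\fs,\fs]$ and (iii) holds.
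\end{proof}

\begin{proposition}\label{heintze} \cite{Hz}
A solvable group of Iwasawa type and algebraic rank one admits a left-invariant metric of
negative curvature.
\end{proposition}

Any two left-invariant metrics on a Lie group are bi-Lipschitz equivalent. Hence every
solvmanifold of Iwasawa type and algebraic rank one is Gromov hyperbolic.

\begin{proposition}\label{berger} \cite{Be}, \cite{S}
A complete, simply-connected, irreducible Riemannian manifold whose holonomy group is not
transitive on the unit sphere is a symmetric space.
\end{proposition}

\begin{notation}\label{star}
Let $S$ be of Iwasawa type. For $X,Y\in\fn$ define $X*Y\in\fn$ and $h(X,Y)\in\fa$ by
$$\la X*Y,Z\ra=\la Y,[X,Z]\ra,\qquad \la h(X,Y),A\ra=\la D_AX,Y\ra\qquad(Z\in\fn,\ A\in\fa).$$
If $X\in\fn_\al$ and $Y\in\fn_\beta$, then $X*Y\in\fn_{\beta-\al}$ and $h(X,Y)=\la X,Y\ra\al$. In
particular $X*Y=0$ when $\al=\beta$.
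\end{notation}

The Levi-Civita connection is a linear map $\nabla:\fs\to\so(\fs)$. For $A\in\fa$ and $X,Y\in\fn$,
Koszul's formula gives
\begin{equation}\label{connection}
\nabla_A=0,\qquad \nabla_XA=-D_AX,\qquad \nabla_XY=\half\bigl([X,Y]-X*Y-Y*X\bigr)+h(X,Y).
\end{equation}
We write $R(P,Q)=[\nabla_P,\nabla_Q]-\nabla_{[P,Q]}$ and $R(P,Q,U,V)=\la R(P,Q)U,V\ra$. With this
convention,
$$K\leq0\quad\text{means}\quad R(P,Q,P,Q)\geq0\text{ for all }P,Q\in\fs.$$

We shall also use the standard expressions for the Ricci tensor; see \cite{Wt1}. Let $\{X_j\}$
be an orthonormal basis of $\fn$ with $X_j\in\fn_{\al_j}$. For $A,B\in\fa$ and a unit vector
$X\in\fn_\al$,
\begin{equation}\label{ricci}
\begin{aligned}
\ric(A,B)&=-\sum_j\la\al_j,A\ra\la\al_j,B\ra,\\
\ric(X,X)&=-\half\sum_{j,k}\la[X,X_j],X_k\ra^2+\fourth\sum_{j,k}\la[X_j,X_k],X\ra^2-\sum_j\la\al_j,\al\ra.
\end{aligned}
\end{equation}

\begin{example}\label{DR}
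Suppose that $\fa$ is spanned by a unit vector $A$ and that $D_A$ has exactly the eigenvalues
$\half$ and $1$, with eigenspaces $\fv$ and $\fz$. For $Z\in\fz$ define $J_Z\in\so(\fv)$ by
$J_ZX=X*Z$. If $J_Z^2=-|Z|^2\Id$ for all $Z$, then $S$ is a {\it Damek--Ricci space}, and we refer to
$\fz$, the center of $\fn$, as its center. These spaces are Einstein and have $K\leq0$; see
\cite{DR}, \cite{BTV}. Being also Gromov hyperbolic, they are irreducible. By Cowling, Dooley,
Kor\'anyi and Ricci \cite{CDKR}, such a space is symmetric if and only if it satisfies the
{\it $J^2$-condition}:
$$J_{Z_1}J_{Z_2}u\in\{J_Zu:Z\in\fz\}\quad\text{whenever $u\in\fv$ and $Z_1\perp Z_2$.}$$
This holds trivially if $\dim\fz=1$. If $\fz$ has an orthonormal basis $\{Z_1,Z_2\}$, then
$J_{Z_1}$, $J_{Z_2}$ and $J_{Z_1}J_{Z_2}$ make $\fv$ a quaternionic vector space $\bH^k$, and the
$J^2$-condition fails. There is one such space for each $k\geq1$, of dimension $4k+3$.
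\end{example}

\section{A Decomposition of the Curvature Tensor}

In this section $S$ is an arbitrary solvmanifold of Iwasawa type. We complete the square in the
curvature tensor so as to remove all terms involving $\fa$. For Damek--Ricci spaces, related
expressions for the sectional curvature are well known; see \cite{BTV}.

\begin{notation}\label{piT}
(i) Define a skew-symmetric bilinear map $\pi:\fs\times\fs\to\fn$ by
$\la\pi(P,Q),W\ra=\la\nabla_WP,Q\ra$ for $W\in\fn$. By (\ref{connection}), for $A,B\in\fa$ and
$X,Y\in\fn$,
\begin{equation}\label{pi}
\pi(A,B)=0,\qquad\pi(A,Y)=-D_AY,\qquad\pi(X,Y)=\half\bigl(Y*X-X*Y-[X,Y]\bigr).
\end{equation}
In particular,
\begin{equation}\label{piweight}
\pi(\fn_\al,\fn_\beta)\subset\fn_{\al+\beta}+\fn_{\al-\beta}+\fn_{\beta-\al}.
\end{equation}

(ii) Define a symmetric bilinear form $T$ on $\Lambda^2\fs$ by
\begin{equation}\label{T}
R(P,Q,U,V)=\la\pi(P,Q),\pi(U,V)\ra+T(P,Q,U,V).
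\end{equation}
Equivalently, $T(P,Q,U,V)=\la(R(P,Q)-\nabla_{\pi(P,Q)})U,V\ra$.

(iii) For $X,Y,Z,W\in\fn$ set
\begin{align*}
F(X,Z;Y,W)&=\la X*Z,W*Y\ra+\la Z*X,Y*W\ra+2\la h(X,Z),h(Y,W)\ra,\\
C(X,Y,Z,W)&=\la[X,Y],[Z,W]\ra+F(X,Z;Y,W)-F(Y,Z;X,W),\\
c(X,Y)&=C(X,Y,X,Y).
\end{align*}
\end{notation}

Since $F(X,Z;Y,W)=F(Y,W;X,Z)=F(Z,X;W,Y)$, the tensor $C$ is a symmetric bilinear form on
$\Lambda^2\fn$. From Notation \ref{star} we read off that
\begin{equation}\label{weight}
C(\fn_\al,\fn_\beta,\fn_\gamma,\fn_\delta)=0\quad\text{unless}\quad\al+\beta=\gamma+\delta,
\end{equation}
and that for $X\in\fn_\al$ and $Y\in\fn_\beta$,
\begin{equation}\label{c}
c(X,Y)=|[X,Y]|^2-|X*Y|^2-|Y*X|^2+2\la\al,\beta\ra\bigl(|X|^2|Y|^2-\la X,Y\ra^2\bigr).
\end{equation}

\begin{proposition}\label{decomp}
The tensor $T$ vanishes if one of its arguments lies in $\fa$, and for $X,Y,Z,W\in\fn$,
\begin{equation}\label{TC}
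4T(X,Y,Z,W)=C(X,Y,Z,W)+C(X,Z,Y,W)-C(Y,Z,X,W).
\end{equation}
In particular, if $P,Q\in\fs$ have $\fn$-components $X,Y$, then
\begin{equation}\label{sect}
R(P,Q,P,Q)=|\pi(P,Q)|^2+\half c(X,Y).
\end{equation}
\end{proposition}

\begin{proof}
For $A\in\fa$ and $Q\in\fs$ we have $R(A,Q)=-\nabla_{[A,Q]}=\nabla_{\pi(A,Q)}$, which gives the first
statement. For arguments in $\fn$,
$$T(X,Y,Z,W)=\la\nabla_XZ,\nabla_YW\ra-\la\nabla_YZ,\nabla_XW\ra-\la[X,Y]+\pi(X,Y),\pi(Z,W)\ra.$$
Thus by (\ref{connection}) and (\ref{pi}), $4T(X,Y,Z,W)$ equals
\begin{align*}
&\la[X,Z]-X*Z-Z*X,\ [Y,W]-Y*W-W*Y\ra+4\la h(X,Z),h(Y,W)\ra\\
-{}&\la[Y,Z]-Y*Z-Z*Y,\ [X,W]-X*W-W*X\ra-4\la h(Y,Z),h(X,W)\ra\\
+{}&\la[X,Y]-X*Y+Y*X,\ [Z,W]+Z*W-W*Z\ra.
\end{align*}
Twelve terms pair a bracket with a product $*$. Group them by the second factor of that
product. The three in which it is $W$ add up to
$$\la-[Y,[X,Z]]+[X,[Y,Z]]+[Z,[X,Y]],\,W\ra=0,$$
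and the other three groups vanish by the Jacobi identity in the same way. The three terms
pairing two brackets are those on the right side of (\ref{TC}). The remaining terms in the three
lines are, respectively,
\begin{gather*}
F(X,Z;Y,W)+F(Z,X;Y,W),\qquad -F(Y,Z;X,W)-F(Z,Y;X,W),\\
F(X,Y;Z,W)-F(Y,X;Z,W),
\end{gather*}
and these are the six values of $F$ on the right side of (\ref{TC}). Taking $Z=X$ and $W=Y$ gives
(\ref{sect}).
\end{proof}

The following identity is our only use of the Ricci tensor. Its right side vanishes when $S$ is
Einstein.

\begin{proposition}\label{trace}
Let $\{X_j\}$ be an orthonormal basis of $\fn$ with $X_j\in\fn_{\al_j}$. For every unit vector
$X\in\fn_\al$ and every $A\in\fa$,
$$\sum_jc(X,X_j)\la\al_j-\al,A\ra=2\ric(X,X)\la\al,A\ra-2\ric(\al,A).$$
\end{proposition}

\begin{proof}
Put $p=\sum_{j,k}\la[X,X_j],X_k\ra^2$ and $q=\sum_{j,k}\la[X_j,X_k],X\ra^2$. In a non-zero term of $p$
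we have $\al_k=\al_j+\al$. Hence
$$\sum_j\bigl(|[X,X_j]|^2-|X*X_j|^2\bigr)(\al_j-\al)=\sum_{j,k}\la[X,X_j],X_k\ra^2(\al_j-\al_k)=-p\al.$$
In a non-zero term of $q$ we have $\al_j+\al_k=\al$. Symmetrizing in $j$ and $k$, we get
$$-\sum_j|X_j*X|^2(\al_j-\al)=\sum_{j,k}\la[X_j,X_k],X\ra^2\al_k=\half q\al.$$
Finally $\la X,X_j\ra(\al_j-\al)=0$. So (\ref{c}) yields
$$\sum_jc(X,X_j)(\al_j-\al)=\Bigl(-p+\half q-2\sum_j\la\al_j,\al\ra\Bigr)\al+2\sum_j\la\al_j,\al\ra\al_j.$$
Now take the inner product with $A$ and compare with (\ref{ricci}).
\end{proof}

\section{Rigidity in Higher Rank}

\begin{theorem}\label{iwasawarank}
Let $S$ be an irreducible solvmanifold of Iwasawa type with $K\leq0$ and algebraic rank at least
two. If $\ric_{|\fa\times\fa}$ is a multiple of the inner product, then $S$ is a symmetric space.
\end{theorem}

The hypotheses of the theorem are in force in the next four lemmas. Their purpose is to show that
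$T(X,Y,\cdot,\cdot)=0$ whenever $X$ and $Y$ are root vectors with independent roots. Along a suitable
curve of planes starting at a plane of zero curvature, the square in (\ref{sect}) vanishes to
fourth order. The second derivative of the curvature then gives an inequality, which Proposition
\ref{trace} turns into an equality. The third derivative must therefore vanish too, and this
controls the remaining components of $C$.

\begin{notation}\label{Phi}
For $\al\in\Sigma$ let $\fm_\al$ be the sum of the $\fn_\beta$ with $\beta$ independent of $\al$. Choose
$B\in\fa$ orthogonal to $\al$ but to no root independent of $\al$. Then $D_B$ is zero on $\fn_\al$ and
invertible on $\fm_\al$. Given $X\in\fn_\al$ and $A\in\fa$, we may by (\ref{piweight}) define
$$\Phi_A:\fm_\al\to\fm_\al,\qquad\Phi_AY=D_B^{-1}\bigl(D_AY-\pi(X,Y)\bigr).$$
\end{notation}

\begin{lemma}\label{variation}
Let $X\in\fn_\al$ and $Y\in\fm_\al$. Then $c(X,Y)\geq0$. If $c(X,Y)=0$, then $C(X,Y,\Phi_AY,Y)=0$ for all
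$A\in\fa$.
\end{lemma}

\begin{proof}
For $\ep\in\R$ let $P=A+X+\ep\Phi_AY$ and $Q=B+\ep Y$. By (\ref{pi}),
$$\pi(P,Q)=D_BX+\ep\bigl(-D_AY+\pi(X,Y)+D_B\Phi_AY\bigr)+O(\ep^2)=O(\ep^2).$$
Hence (\ref{sect}) gives
$$0\leq R(P,Q,P,Q)=\half\ep^2c(X,Y)+\ep^3C(X,Y,\Phi_AY,Y)+O(\ep^4),$$
and both statements follow.
\end{proof}

\begin{lemma}\label{diagonal}
We have $c(X,Y)=0$ for all $\al\in\Sigma$, $X\in\fn_\al$ and $Y\in\fm_\al$.
\end{lemma}

\begin{proof}
By (\ref{weight}) it is enough to consider root vectors $Y$. Let $\Sigma'$ be the set of roots $\al$
such that $c$ is not identically zero on $\fn_\al\times\fn_\beta$ for some root $\beta$ independent of
$\al$. Since $c(X,Y)=c(Y,X)$, any such $\beta$ lies in $\Sigma'$ as well.

Suppose that $\Sigma'$ is not empty. It is finite and lies in an open half-space, so the convex cone
it generates has an exposed ray. That is, there exist $\al\in\Sigma'$ and $A\in\fa$ such that
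$\la\al,A\ra=0$, while $\la\beta,A\ra>0$ for every $\beta\in\Sigma'$ independent of $\al$. Choose a unit
vector $X\in\fn_\al$ and an orthonormal basis $\{X_j\}$ of root vectors such that $\al_1$ is independent
of $\al$ and $c(X,X_1)\neq0$. By the hypothesis on the Ricci tensor, $\ric(\al,A)=0$. So Proposition
\ref{trace} reads
$$\sum_jc(X,X_j)\la\al_j,A\ra=0.$$
The terms with $\al_j$ parallel to $\al$ are zero. If $\al_j$ is independent of $\al$ and
$c(X,X_j)\neq0$, then $c(X,X_j)>0$ by Lemma \ref{variation}, and $\la\al_j,A\ra>0$ because
$\al_j\in\Sigma'$. Thus all the terms are non-negative and the first is positive, a contradiction.
\end{proof}

By the last two lemmas, the cubic form $C(X,Y,\Phi_AY,Y)$ in $Y$ vanishes identically on $\fm_\al$.
Polarizing, we find that for $X\in\fn_\al$, $A\in\fa$ and $Y_1,Y_2,Y_3\in\fm_\al$,
\begin{equation}\label{cubic}
\sum_{\{i,j,k\}=\{1,2,3\}}C(X,Y_i,\Phi_AY_j,Y_k)=0.
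\end{equation}

\begin{lemma}\label{offdiagonal}
Let $\al,\beta,\gamma,\delta$ be roots. If $\al$ and $\beta$ are independent and
$\{\gamma,\delta\}\neq\{\al,\beta\}$, then $C(\fn_\al,\fn_\beta,\fn_\gamma,\fn_\delta)=0$.
\end{lemma}

\begin{proof}
By (\ref{weight}) we may assume that $\al+\beta=\gamma+\delta$. Then neither $\gamma$ nor $\delta$ equals
$\al$ or $\beta$. We are free to interchange $\al$ and $\beta$. Throughout the proof $X$, $Y$, $U$, $V$
denote non-zero vectors in $\fn_\al$, $\fn_\beta$, $\fn_\gamma$, $\fn_\delta$.

We first suppose that $\gamma$ and $\delta$ are independent. If each of $\al,\beta$ were parallel to one
of $\gamma,\delta$, then $\al+\beta=\gamma+\delta$ would force $\{\gamma,\delta\}=\{\al,\beta\}$. So we may assume
that $\gamma$ and $\delta$ are both independent of $\al$, and (\ref{cubic}) applies to $Y,U,V$. It remains
true with $\Phi_A$ replaced by $\Phi_A-\Phi_0$, which acts on each $\fn_\mu\subset\fm_\al$ as the scalar
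$t_\mu=\la\mu,A\ra/\la\mu,B\ra$. Since $\beta\neq\gamma,\delta$, we have $\al+\gamma\neq\beta+\delta$ and
$\al+\delta\neq\beta+\gamma$. By (\ref{weight}), what is left of the identity is
$$(t_\gamma-t_\delta)\,C(X,Y,U,V)=0.$$
Choosing $A$ orthogonal to $\delta$ but not to $\gamma$, we get $C(X,Y,U,V)=0$.

We next suppose that $\delta=t\gamma$ with $t>0$. Then $\al+\beta=(1+t)\gamma$. Hence $\gamma$ is independent of
$\al$ and of $\beta$, and we may assume that $\la\al,\gamma\ra>0$. By Lemma \ref{diagonal} and (\ref{c}),
every non-zero $U'\in\fn_\gamma$ satisfies
$$|X*U'|^2+|U'*X|^2=|[X,U']|^2+2\la\al,\gamma\ra|X|^2|U'|^2>0.$$
Therefore one of $\pm(\gamma-\al)$, and necessarily only one, is a root. Call it $\eta$. Then
$X*U'+U'*X$ is a non-zero element of $\fn_\eta$. By (\ref{pi}),
$$\la\pi(X,W),U'\ra=-\half\la W,\,X*U'+U'*X\ra\qquad(W\in\fn_\eta).$$
So no non-zero vector in $\fn_\gamma$ is orthogonal to $\pi(X,\fn_\eta)$. It follows that we can choose
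$W\in\fn_\eta$ such that the $\fn_\gamma$-component of $\Phi_0W$ is $U$.

Apply (\ref{cubic}) with $A=0$ to $Y,W,V$, and split each $\Phi_0Y_j$ into root vectors. Each resulting
term is a value of $C$ on $\fn_\al\times\fn_\lambda\times\fn_\mu\times\fn_\nu$, where $\lambda,\mu,\nu$ are all
independent of $\al$, and $\lambda,\nu$ are two different members of the list
$$\beta=(1+t)\gamma-\al,\qquad\eta=\pm(\gamma-\al),\qquad\delta=t\gamma.$$
By (\ref{weight}) and the case already treated, such a term vanishes unless $\al+\lambda=\mu+\nu$ with
$\mu$ parallel to $\nu$. In particular $\al+\lambda$ must be a positive multiple of $\nu$. We examine the
three values of $\lambda$.
\begin{itemize}
\item If $\lambda=\delta$, then $\al+\lambda=t\gamma+\al$ is a multiple of neither $\beta$ nor $\eta$.
\item If $\lambda=\eta$, then $\al+\lambda$ is $\gamma$ or $2\al-\gamma$. The only possibility is
$\al+\lambda=\gamma$, $\nu=\delta$ and $\mu=(1-t)\gamma$. But here $\mu$ is a root occurring in $\Phi_0Y$, so by
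(\ref{piweight}) it is $(1+t)\gamma$ or $\pm((1+t)\gamma-2\al)$. This is impossible.
\item If $\lambda=\beta$, then $\al+\lambda=(1+t)\gamma$, so $\nu=\delta$ and $\mu=\gamma$.
\end{itemize}
Thus the only surviving term is $C(X,Y,U,V)$, which must be zero.
\end{proof}

\begin{lemma}\label{commutator}
If $X\in\fn_\al$ and $Y\in\fn_\beta$, where $\al$ and $\beta$ are independent, then
$$[\nabla_X,\nabla_Y]=\nabla_{[X,Y]+\pi(X,Y)}.$$
\end{lemma}

\begin{proof}
The assertion is that $T(X,Y,\cdot,\cdot)=0$. By Proposition \ref{decomp} it suffices to evaluate on
root vectors $Z\in\fn_\gamma$ and $W\in\fn_\delta$. By (\ref{weight}), Lemma \ref{offdiagonal} and the
symmetry of $C$, we have $C(\fn_\mu,\fn_\nu,\fn_{\mu'},\fn_{\nu'})=0$ unless $\{\mu,\nu\}=\{\mu',\nu'\}$ or all
four roots are parallel. So all three terms in (\ref{TC}) vanish unless
$\{\gamma,\delta\}=\{\al,\beta\}$. We may thus assume that $Z\in\fn_\al$ and $W\in\fn_\beta$. Then
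$$4T(X,Y,Z,W)=C(X,Y,Z,W)+C(Z,Y,X,W).$$
The right side is half the coefficient of $st$ in $c(X+sZ,Y+tW)$, which is zero by Lemma
\ref{diagonal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iwasawarank}]
For each line $\ell\subset\fa$ spanned by a root, let $\fn_\ell=\sum_{\al\in\ell}\fn_\al$ and
$$L_\ell=\{\nabla_X:X\in\fn_\ell\},\qquad L^\ell=\sum_{\ell'\neq\ell}L_{\ell'}.$$
Let $\fk_\ell$ be the subalgebra of $\so(\fs)$ generated by $L_\ell$, and let $\fk=\sum_\ell\fk_\ell$. By Lemma
\ref{commutator} and (\ref{piweight}), $[L_\ell,L^\ell]\subset L^\ell$. Hence $[\fk_\ell,L^\ell]\subset L^\ell$.
Since also $[\fk_\ell,L_\ell]\subset\fk_\ell$, the space $\fk$ is invariant under bracketing with every
$\nabla_X$. Therefore $\fk$ is the Lie algebra generated by all the operators $\nabla_P$, $P\in\fs$.

By (\ref{connection}), the elements of $L_\ell$ preserve $\ell+\fn_\ell$ and annihilate $\fa\cap\ell^\perp$.
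The same is then true of the elements of $\fk_\ell$. As they are skew-symmetric, they map $\ell$ into
$\fn_\ell$. Consequently
$$\fk\cdot\fa\subset\fn.$$

In a left-invariant frame, parallel transport along a curve is given by an equation
$v'=-\nabla_{\xi(t)}v$ with $\xi(t)\in\fs$. So the holonomy group of $S$ lies in the connected Lie subgroup
of $\operatorname{SO}(\fs)$ with Lie algebra $\fk$. The orbit of a unit vector of $\fa$ under this subgroup
has dimension at most $\dim\fn\leq\dim\fs-2$, and so it is not the whole unit sphere. By Proposition
\ref{berger}, $S$ is symmetric.
\end{proof}

\begin{theorem}\label{rank}
{\rm(i)} Every homogeneous Einstein manifold with $K\leq0$ is a Riemannian product whose factors are
symmetric spaces or Einstein solvmanifolds of Iwasawa type and algebraic rank one.

{\rm(ii)} Let $M$ be a simply-connected, irreducible homogeneous manifold with $K\leq0$ which is
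Einstein, or more generally a Ricci soliton. If $M$ is not Gromov hyperbolic, for instance if it
contains a flat plane, then $M$ is a symmetric space.
\end{theorem}

\begin{proof}
The manifold in (i) is simply-connected, and its de Rham factors are homogeneous and Einstein with
$K\leq0$. Apply Proposition \ref{structure} to each factor, and Theorem \ref{iwasawarank} to those of
algebraic rank at least two. In (ii), $M$ is not a line, so it has no Euclidean factor. The
solvmanifold given by Proposition \ref{structure} has algebraic rank at least two by Proposition
\ref{heintze}, and Theorem \ref{iwasawarank} applies.
\end{proof}

\begin{remark}\label{sharp}
(i) The condition on the Ricci tensor cannot be omitted. Let $\fa$ be two-dimensional and let $\fn$ be
abelian with orthonormal basis $X\in\fn_\al$, $Y\in\fn_\beta$, where $\al,\beta$ are independent and
$\la\al,\beta\ra>0$. Then $K\leq0$ by (\ref{c}) and (\ref{sect}). The holonomy algebra contains
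$\al\wedge X$, $\beta\wedge Y$ and $X\wedge Y$, so it is $\so(4)$. As the curvature is not constant, $S$ is
irreducible and not symmetric.

(ii) Nor can homogeneity be omitted. Consider the well-known complete Einstein metric
$$V^{-1}dr^2+V\,d\theta^2+r^2(dx^2+dy^2),\qquad V=r^2-r^{-1},$$
on $\R^4$, where $r\geq1$ and $\theta$ has period $4\pi/3$. Its curvature operator has the non-positive
eigenvalues $-1+r^{-3}$ and $-1-\half r^{-3}$. It is irreducible and not symmetric, and it contains the
flat plane $r=1$.
\end{remark}

\section{Complex Sectional Curvature and Wolter's Conjecture}

\begin{notation}
Extend all tensors, including $\la\,,\,\ra$, complex multilinearly, and write $|P|^2=\la P,\bar P\ra$. A
Riemannian manifold has {\it non-positive complex sectional curvature}, written $K_\bC\leq0$, if
$R(P,Q,\bar P,\bar Q)\geq0$ for all complex tangent vectors $P,Q$. It has {\it non-positive curvature
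operator} if $R(\sigma,\sigma)\geq0$ for all real $2$-vectors $\sigma$. The second condition implies the
first, and the first implies $K\leq0$. Each holds for a product if and only if it holds for the
factors, and both hold for symmetric spaces of non-compact type.
\end{notation}

\begin{theorem}\label{complex}
A homogeneous Einstein manifold of negative Ricci curvature has $K_\bC\leq0$ if and only if it is a
Riemannian product in which each factor is either a symmetric space of non-compact type or, up to
scaling, a Damek--Ricci space with two-dimensional center.
\end{theorem}

Theorem \ref{rank} reduces the proof to algebraic rank one, which we treat in three propositions. We
use the following consequence of Proposition \ref{decomp}: if $P,Q\in\fs^\bC$ have
$\fn^\bC$-components $X,Y$, then
\begin{equation}\label{csect}
R(P,Q,\bar P,\bar Q)=|\pi(P,Q)|^2+T(X,Y,\bar X,\bar Y).
\end{equation}
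The gain from complexifying is that the square can be made to vanish even though $\fa$ is a line. The
splitting of $\fv$ into planes in the next proof is also used in Heber's work on harmonic spaces
\cite{Hb3}.

\begin{proposition}\label{rankone}
An Einstein solvmanifold of Iwasawa type and algebraic rank one with $K_\bC\leq0$ is, up to scaling, a
real hyperbolic space or a Damek--Ricci space.
\end{proposition}

\begin{proof}
Let $A\in\fa$ be the unit vector for which $D=D_A$ is positive-definite, and scale the metric so that
the largest eigenvalue of $D$ is $1$. The corresponding eigenspace $\fz$ is central in $\fn$. Let $\fv$ be
its orthogonal complement in $\fn$. If $\fv=0$, we have a real hyperbolic space, so assume $\fv\neq0$.

Fix a unit vector $Z\in\fz$ and define $J\in\so(\fv)$ by $JY=Y*Z$. It maps the $\lambda$-eigenspace of $D$
into the $(1-\lambda)$-eigenspace, so $J^2$ commutes with $D$. Let $E=2D+J^2$, a symmetric operator on
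$\fv$. Since $Z$ is central, (\ref{pi}) and (\ref{TC}) give, for $Y,W\in\fv$,
\begin{equation}\label{ZY}
\pi(Z,Y)=\half JY,\qquad T(Z,Y,Z,W)=\half C(Z,Y,Z,W)=\half\la EY,W\ra.
\end{equation}
Proposition \ref{trace} with $X=Z$ now says that
\begin{equation}\label{trE}
\tr_{\fv}\bigl(E(\Id-D)\bigr)=0.
\end{equation}

Decompose $\fv$ orthogonally into $\ker J$ and planes invariant under both $D$ and $J$. On $\ker J$ the
operator $E(\Id-D)=2D(\Id-D)$ is positive-definite. Each of the planes has an orthonormal basis
$\{Y_0,Y_1\}$ with
$$DY_0=\lambda Y_0,\qquad DY_1=\mu Y_1,\qquad JY_0=sY_1,\qquad JY_1=-sY_0,$$
where $\lambda+\mu=1$ and $s>0$. Its contribution to (\ref{trE}) is
$\mu(2\lambda-s^2)+\lambda(2\mu-s^2)$. Set
$$Y=\sqrt\mu\,Y_0-i\sqrt\lambda\,Y_1,\qquad t=\frac{is}{2\sqrt{\lambda\mu}},\qquad P=Z+tA.$$
Then $\pi(P,Y)=\half JY-tDY=0$. By (\ref{csect}) and (\ref{ZY}),
$$0\leq2R(P,Y,\bar P,\bar Y)=\la EY,\bar Y\ra=\mu(2\lambda-s^2)+\lambda(2\mu-s^2).$$
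So every plane contributes non-negatively to (\ref{trE}). It follows that $\ker J=0$ and that
$R(P,Y,\bar P,\bar Y)=0$ for each plane.

Thus $Y$ is a null vector of the semi-definite Hermitian form
$(W,W')\mapsto R(P,W,\bar P,\bar W')$ on $\fv^\bC$, and hence lies in its kernel. By (\ref{T}) and
(\ref{ZY}) this means that $EY=0$, that is, $s^2=2\lambda=2\mu=1$. We conclude that $D=\half\Id$ and
$J^2=-\Id$ on $\fv$. As $Z$ was arbitrary, $S$ is a Damek--Ricci space.
\end{proof}

For the next three results, $S$ is a Damek--Ricci space as in Example \ref{DR}. Let $\{Z_1,\dots,Z_m\}$ be
an orthonormal basis of $\fz$ and put $J_k=J_{Z_k}$. The $J_k$ are anti-commuting orthogonal complex
structures on $\fv$. For $X,Y\in\fv$ and $Z,W\in\fz$, equation (\ref{pi}) becomes
\begin{equation}\label{piDR}
\pi(X,Y)=-\half\sum_k\la J_kX,Y\ra Z_k,\qquad\pi(Z,X)=\half J_ZX,\qquad\pi(Z,W)=0.
\end{equation}

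\begin{lemma}\label{TDR}
Let $X,Y\in\fv^\bC$ and $Z,W\in\fz^\bC$. Then
$$T(X+Z,Y+W,\bar X+\bar Z,\bar Y+\bar W)=\fourth\tau(X,Y)+|Z\wedge W|^2+\half\re\la[J_{\bar Z},J_{\bar W}]X,Y\ra,$$
where $|Z\wedge W|^2=|Z|^2|W|^2-|\la Z,\bar W\ra|^2$ and
$$\tau(X,Y)=|X\wedge Y|^2+\sum_k\Bigl(|\la J_kX,Y\ra|^2+|\la J_kX,\bar Y\ra|^2+\la J_kX,\bar X\ra\la J_kY,\bar Y\ra\Bigr).$$
\end{lemma}

\begin{proof}
By Notation \ref{piT}(iii), the components of $C$ allowed by (\ref{weight}) are
\begin{align*}
C(X,Y,X',Y')&=\la[X,Y],[X',Y']\ra+\half\la X\wedge Y,X'\wedge Y'\ra,\\
C(Z,W,Z',W')&=2\la Z\wedge W,Z'\wedge W'\ra,\\
C(X,Z,Y,W)&=\la X,Y\ra\la Z,W\ra-\la J_ZY,J_WX\ra=\half\la[J_Z,J_W]X,Y\ra,
\end{align*}
where $X',Y'\in\fv^\bC$ and $Z',W'\in\fz^\bC$. The last expression is skew-symmetric in $X$ and $Y$, so
(\ref{TC}) gives $T(\fv,\fz,\cdot,\cdot)=0$ and $4T(X,Y,Z,W)=\la[J_Z,J_W]X,Y\ra$. It also gives
$T(Z,W,\bar Z,\bar W)=|Z\wedge W|^2$ and $4T(X,Y,\bar X,\bar Y)=\tau(X,Y)$.
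\end{proof}

\begin{proposition}\label{large}
If $m\geq3$ and $K_\bC\leq0$, then $S$ is symmetric.
\end{proposition}

\begin{proof}
Let $I=J_1J_2$. This is an orthogonal complex structure which anti-commutes with $J_1$ and $J_2$ and
commutes with $J_k$ for $k\geq3$. For a unit vector $u\in\fv$ put $f_k(u)=\la J_ku,Iu\ra$. The vectors $J_ku$
are orthonormal and the basis of $\fz$ is arbitrary. So the $J^2$-condition will follow once we show
that
\begin{equation}\label{goal}
\sum_{k\geq3}f_k(u)^2\geq1.
\end{equation}

Let $X=u+iIu$ and $W=Z_1+iZ_2$. Then $J_2X=iJ_1X$, so $J_WX=0$ and $J_{\bar W}X=2J_1X$. Given
$Y\in\fv^\bC$ and $\ep\in\R$, set
\begin{gather*}
a=-\half\la J_1X,Y\ra,\qquad Z=-\half\sum_{k\geq3}\la J_kJ_1X,Y\ra Z_k,\\
P=X+\ep(aA+Z),\qquad Q=W+\ep Y.
\end{gather*}
By (\ref{pi}) and (\ref{piDR}), $\pi(P,Q)=-\half\ep\sum_{k\geq3}\la J_kX,Y\ra Z_k+O(\ep^2)$. Moreover,
$|Z\wedge W|^2=2|Z|^2$ and $\half\la[J_{\bar Z},J_{\bar W}]X,Y\ra=-4|Z|^2$. By (\ref{csect}) and Lemma
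\ref{TDR}, dividing $4R(P,Q,\bar P,\bar Q)$ by $\ep^2$ and letting $\ep\to0$ gives
\begin{equation}\label{second}
\tau(X,Y)+\sum_{k\geq3}\Bigl(|\la J_kX,Y\ra|^2-2|\la J_kJ_1X,Y\ra|^2\Bigr)\geq0.
\end{equation}

Now take $Y=w+iIw$, where $w=J_3J_1u$ and hence $Iw=J_3J_2u$. For $y\in\fv$ write
$\psi(y)=\la y,w\ra^2+\la y,Iw\ra^2$. If a real operator $L$ commutes with $I$, then $\la LX,Y\ra=0$ and
$|\la LX,\bar Y\ra|^2=4\psi(Lu)$. If $L$ anti-commutes with $I$, the same holds with $Y$ and $\bar Y$
interchanged. Also $\la J_kX,\bar X\ra$ is zero for $k=1,2$ and is $-2if_k(u)$ for $k\geq3$, and similarly
for $Y$. Using $J_2X=iJ_1X$ once more, we can rewrite (\ref{second}) as
\begin{equation}\label{third}
1-\psi(u)+2\psi(J_1u)+\sum_{k\geq3}\bigl(\psi(J_ku)-f_k(u)f_k(w)-2\psi(J_kJ_1u)\bigr)\geq0.
\end{equation}
The anti-commutation relations give
$$\psi(u)=\psi(J_3u)=0,\qquad\psi(J_1u)=f_3(u)^2,\qquad\psi(J_3J_1u)=1,\qquad f_3(w)=f_3(u).$$
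For $k\geq4$, with $y_k=J_3J_ku$, they give $f_k(w)=-f_k(u)$ and
$$\psi(J_ku)=\la y_k,J_1u\ra^2+\la y_k,J_2u\ra^2,\qquad\psi(J_kJ_1u)=\la y_k,Iu\ra^2.$$
So (\ref{third}) says that for every unit vector $u$,
\begin{equation}\label{fourthineq}
\sum_{k\geq3}f_k(u)^2+\sum_{k\geq4}\bigl(\la y_k,J_1u\ra^2+\la y_k,J_2u\ra^2-2\la y_k,Iu\ra^2\bigr)\geq1.
\end{equation}

The operators $J_1,J_2,I$ satisfy the quaternion relations. Hence $\rho=\half(\Id+J_1+J_2+I)$ is
orthogonal, and conjugation by $\rho$ permutes $J_1,J_2,I$ cyclically. Furthermore, $\rho$ commutes with
$J_kI$ and $J_3J_k$ for $k\geq3$. Thus replacing $u$ by $\rho u$ leaves each $f_k(u)$ unchanged and permutes
the three inner products with $y_k$ cyclically. When we average (\ref{fourthineq}) over $u$, $\rho u$ and
$\rho^2u$, the second sum cancels, and we obtain (\ref{goal}).
\end{proof}

\begin{proposition}\label{two}
If $m=2$, then $K_\bC\leq0$, but the curvature operator is not non-positive.
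\end{proposition}

\begin{proof}
Again let $I=J_1J_2$. If $Z\wedge W=\zeta\,Z_1\wedge Z_2$, the expression in Lemma \ref{TDR} is
$$\fourth\tau(X,Y)+|\zeta|^2+\re\bigl(\bar\zeta\la IX,Y\ra\bigr)\geq\fourth\bigl(\tau(X,Y)-|\la IX,Y\ra|^2\bigr).$$
By (\ref{csect}), it is enough for the first statement to prove that the right side is non-negative.
It is a Hermitian form in $X\wedge Y$, so we may assume that $|X|=|Y|=1$ and $\la X,\bar Y\ra=0$. The
linear function $Z\mapsto\la J_ZX,\bar X\ra$ on $\fz$ takes imaginary values, and a rotation of the basis
$\{Z_1,Z_2\}$ changes neither $\tau$ nor $I$. So we may also assume that $\la J_2X,\bar X\ra=0$. Then
$$\tau(X,Y)\geq1+\la J_1X,\bar X\ra\la J_1Y,\bar Y\ra+|\la J_2X,Y\ra|^2.$$
Write $X=X_++X_-$ and $Y=Y_++Y_-$ according to the $(\pm i)$-eigenspaces of $J_1$. There are
$\theta,\phi\in[0,\pi]$ with
\begin{alignat*}{2}
\la J_1X,\bar X\ra&=i\cos\theta,\qquad&2|X_+||X_-|&=\sin\theta,\\
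\la J_1Y,\bar Y\ra&=i\cos\phi,&2|Y_+||Y_-|&=\sin\phi.
\end{alignat*}
The two eigenspaces are isotropic and are interchanged by $J_2$. With $b_\pm=\la J_2X_\pm,Y_\pm\ra$ we
therefore have $\la J_2X,Y\ra=b_++b_-$ and $\la IX,Y\ra=-i(b_+-b_-)$. Hence
$$|\la IX,Y\ra|^2-|\la J_2X,Y\ra|^2\leq4|b_+||b_-|\leq\sin\theta\sin\phi,$$
and so
$$\tau(X,Y)-|\la IX,Y\ra|^2\geq1-\cos\theta\cos\phi-\sin\theta\sin\phi\geq0.$$

For the second statement, take a unit vector $u\in\fv$ and let $\sigma=u\wedge Iu+J_1u\wedge J_2u$. The four
vectors here are orthonormal, and $[u,Iu]=[J_1u,J_2u]=0$. Thus $\pi(\sigma)=0$. By (\ref{TC}) and the formula
for $C$ in the proof of Lemma \ref{TDR},
$$4R(\sigma,\sigma)=4T(\sigma,\sigma)=|\sigma|^2+\sum_{k=1}^2\la(\Lambda^2J_k)\sigma,\sigma\ra.$$
Since $(\Lambda^2J_k)\sigma=-\sigma$ for $k=1,2$, this equals $-|\sigma|^2<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
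The products in the statement have $K_\bC\leq0$ by Proposition \ref{two}. Conversely, if $K_\bC\leq0$, then by
Theorem \ref{rank} every non-symmetric de Rham factor is a solvmanifold of Iwasawa type and algebraic rank
one. By Proposition \ref{rankone} it is a Damek--Ricci space up to scaling. Its center is two-dimensional
by Example \ref{DR} and Proposition \ref{large}.
\end{proof}

\begin{corollary}[Wolter's conjecture]\label{wolter}
A homogeneous Einstein manifold with non-positive curvature operator is a symmetric space.
\end{corollary}

\begin{proof}
Such a manifold has $K_\bC\leq0$, so it is a product as in Theorem \ref{complex}. Each factor has
non-positive curvature operator, and Proposition \ref{two} excludes the non-symmetric ones.
\end{proof}

\end{document}
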